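\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,top=3cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{amssymb,amsmath,mathrsfs,booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shB}{\mathscr{B}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shM}{\mathscr{M}}
\newcommand{\diff}{\mathfrak{d}}
\newcommand{\bu}{\bar{u}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
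\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\quadand}{\quad\text{and}\quad}

\begin{document}

\title[The Hasse principle with good reduction everywhere]
{Failure of the Hasse principle with good reduction everywhere over $\QQ(\sqrt5)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an algebraic space that is smooth and proper over the ring of integers in $\QQ(\sqrt5)$, has points over all completions, and admits no section. This ring has no non-trivial \'etale coverings and carries no abelian schemes, so the classical sources of such examples are absent. Our obstruction is a transcendental Brauer class on a family of unirational threefolds, and is located at the two real places. The family arises from a conic bundle of Artin--Mumford type, by a small resolution that remains smooth where the nodes collide. The corresponding problems for schemes, and over $\ZZ$, are left open.
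\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a number field and $Y\ra\Spec(\O_F)$ be a smooth proper morphism with geometrically connected fibers. For fields of small discriminant such morphisms are so rare that one may wonder whether they always have a section. Poonen asked this for $F=\QQ$, and Buzzard pointed out that the quadric of the $E_8$-lattice is a counterexample \cite{Poonen}. It fails for a local reason, having no real points. This led Dalawat \cite{Dalawat} to ask \emph{whether a section exists as soon as there are points over all completions}. In other words: does good reduction everywhere force the Hasse principle?

Over suitable number rings the answer is negative, for classical reasons. One may take an abelian scheme with non-trivial Tate--Shafarevich group; Bernasconi, Martin and Patakfalvi discuss an instance over $\QQ(\sqrt5,\sqrt{13})$ (\cite{BMP}, Section 2). One may also compactify a torsor under the norm-one torus of an unramified biquadratic extension. The first method needs an abelian scheme over $\O_F$, the second a finite \'etale covering.

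The heart of the problem thus lies with rings that have neither. By the work of Minkowski, Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin}, these include the rings of integers in
$$
\QQ,\quad \QQ(\sqrt{-1}),\quad \QQ(\sqrt{-3})\quadand \QQ(\sqrt5).
$$
Over each of them, smooth proper schemes have $h^{1,0}=h^{2,0}=0$ in characteristic zero, which excludes curves of positive genus and K3 surfaces. The Galois action on a torsion-free geometric Picard group is unramified, hence trivial, so in this case all algebraic Brauer classes are constant. Projective homogeneous varieties such as Buzzard's quadric satisfy the Hasse principle, by a result of Harder \cite{Harder}. To our knowledge, no counterexample was known over any of the four rings. We settle the case $\QQ(\sqrt5)$, in the category of algebraic spaces:

\begin{maintheorem}
(See Thm.\ \ref{hasse})
Let $F=\QQ(\sqrt5)$, or any number field that contains $\sqrt5$ and has a real place. Then there is a smooth proper algebraic space $Y\ra\Spec(\O_F)$ of relative dimension ten, with geometrically unirational generic fiber, that has points over every completion of $F$, but over no extension of $F$ of odd degree.
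\end{maintheorem}

The space $Y$ is a bundle of orthogonal Grassmannians over a family of threefolds, and the obstruction is already visible on the latter:

\begin{maintheorem}
(See Thm.\ \ref{threefold} and Prop.\ \ref{geometry})
Over the ring of integers in $\QQ(\sqrt5)$ there is a smooth proper algebraic space $X$ of relative dimension three that has sections, and whose generic fiber is geometrically unirational but violates weak approximation at the real places. The obstruction is a quaternion algebra on $X$ that remains non-trivial over $\bar\QQ$.
\end{maintheorem}

Let us state the limits of these results. Our $X$ is not a scheme, and we do not know whether such examples exist among schemes over this ring. Nor do we decide the case $F=\QQ$. Our example starts from a smooth conic without real points, and such a conic does not exist over $\ZZ$.

The first transcendental obstructions to the Hasse principle are due to Harari \cite{Harari}. They live on conic bundles of the kind introduced by Artin and Mumford \cite{AM}, and this is the earlier work closest to ours. The role of the places of good reduction in the Brauer--Manin obstruction was examined by Colliot-Th\'el\`ene and Skorobogatov \cite{CTS}, Bright and Newton \cite{BN}, and Pagano \cite{Pagano}. In these investigations one is free to have bad reduction at other primes. For us the whole difficulty is to have none.

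As in the approach of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, we consider the conic of a symbol $(\delta,g_1g_2)$ over a rational surface, and on it the Brauer class $(\delta,g_2)$. The conic bundle has nodes over the intersection of the curves $g_1=0$ and $g_2=0$. In our example the nodes are irrational, so they must collide modulo certain primes, and blowing them up would destroy good reduction. The central point is that a \emph{small resolution} is insensitive to such collisions, as long as the choices at the various nodes are coherent. This is expressed by the notion of an \emph{admissible pair} of norm data (Definition \ref{admissible}):

\begin{maintheorem}
(See Thm.\ \ref{resolution} and \ref{azumaya})
Over any number ring, the conic bundle attached to an admissible pair has a small resolution $X$ that is smooth and proper, and the class $(\delta,g_2)$ extends to an Azumaya algebra of degree two on $X$.
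\end{maintheorem}

Over the complex numbers, extensions of Azumaya algebras to non-projective small resolutions appear in the work of Addington \cite{Addington} and Kuznetsov \cite{Kuznetsov} on quadric surface bundles. Our construction is by explicit charts, and includes residue characteristic two.

Admissibility amounts to a system of unit equations, which we solve with the golden ratio. To pass from $X$ to $Y$ we use a definite unimodular form, as in Buzzard's example. Here it serves to discard a prescribed part of the real locus, without imposing any condition at the finite places.

\section{Conic bundles from norm equations}
\label{Conic bundles}

In this section we set up models for conics $N(u)=gw^2$ that behave well where the quadratic extension ramifies. Let $R$ be the ring of integers in a number field, and $S$ be a smooth projective $R$-scheme whose fibers are geometrically connected surfaces. Let $\shB$ be a commutative $\O_S$-algebra that is locally free of rank two and generically \'etale, and write
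$$
S'=\Spec(\shB)\longrightarrow S
$$
for the resulting double covering. The algebra comes with a conjugation $u\mapsto\bu$ and a norm $N(u)=u\bu$. Locally there is a basis $1,\theta$ with $\theta^2-b\theta+c=0$, and we put
$$
\vartheta=\theta-\bar\theta\quadand \delta=\vartheta^2=b^2-4c.
$$
The elements $\vartheta$ generate an invertible ideal $\diff\subset\shB$ that is stable under conjugation. The equation $\delta=0$ defines the \emph{branch locus} in $S$. Throughout, $\PP(\shE)$ denotes the bundle of lines in a locally free sheaf $\shE$.

\begin{definition}
A \emph{norm datum} $(g,\xi)$ consists of an invertible sheaf $\shM$ on $S$, a non-zero section $g$ of $\shM^{\otimes2}$, and a section $\xi$ of $\shM\otimes\shB$, such that $g\equiv N(\xi)$ modulo $\delta$.
\end{definition}

Given a norm datum, consider the subsheaf
$$
\shE=\{(u,w)\mid u\equiv w\xi \text{ modulo }\diff\}\subset(\shM\otimes\shB)\oplus\O_S.
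$$
Locally its sections are uniquely written as $u=w\xi+\vartheta x$ with $x=x_1+x_2\theta$, so $\shE$ is locally free of rank three. Write $\xi=p+q\theta$ and $g=N(\xi)+\delta h$. From $N(\vartheta)=-\delta$ and $\bar\xi x-\xi\bar x=\vartheta(px_2-qx_1)$ we get $gw^2-N(u)=\delta Q$, with
\begin{equation}
\label{ternary form}
Q=x_1^2+bx_1x_2+cx_2^2+(qx_1-px_2)w+hw^2.
\end{equation}
The equations $Q=0$ define a closed subscheme
$$
C(g,\xi)\subset\PP(\shE).
$$
It is a flat family of conics over $S$, because $x_1^2$ has coefficient one. The half-discriminant of $Q$ is
$$
4ch-bpq-p^2-cq^2-b^2h=-g,
$$
so $C(g,\xi)\ra S$ is smooth precisely over the locus $g\neq0$. Outside the branch locus, the equation is simply $N(u)=gw^2$. The Brauer class of the generic fiber is therefore the quaternion symbol $(\delta,g)$.

The Cartier divisor $w=0$ on $C(g,\xi)$ lies in $\PP(\shM\otimes\diff)=\PP(\diff)$, and is given there by $x_1^2+bx_1x_2+cx_2^2=0$. Thus \emph{it does not depend on the norm datum}. We denote it by $H$. Note that $\theta=-x_1/x_2$ identifies $H$ with $S'$. In particular, $H$ is finite and flat over $S$.

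Norm data can be multiplied in the obvious way, and the following fact controls the product:

\begin{lemma}
\label{product}
Let $(g,\xi)$ and $(g',\xi')$ be norm data. Over the open set $g'\neq0$, the schemes $C(gg',\xi\xi')$ and $C(g,\xi)$ are isomorphic, locally in the \'etale topology of $S$.
\end{lemma}

\proof
Over this open set $C(g',\xi')$ is a family of smooth conics, and no fiber is contained in the line $w=0$. So \'etale-locally there is a section of the form $(u',1)$. This means $N(u')=g'$, and $u'\equiv\xi'$ modulo $\diff$. In particular $u'$ is invertible. The map $(u,w)\mapsto(uu',w)$ is then a bijection between the sheaves $\shE$ for $\xi$ and $\xi\xi'$. It identifies the conics, because
$gg'w^2-N(uu')=g'\cdot(gw^2-N(u))$.
\qed

\section{Small resolutions in families}
\label{Small resolutions}

We keep the above setting, and now fix two norm data $(g_1,\xi_1)$ and $(g_2,\xi_2)$. Put
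$$
C_1=C(g_1,\xi_1),\quad C_2=C(g_2,\xi_2)\quadand V=C(g_1g_2,\xi_1\xi_2).
$$
Let $D_i\subset S$ be the zero scheme of $g_i$, and $Z=D_1\cap D_2$ be the schematic intersection.

\begin{definition}
\label{admissible}
The pair of norm data is called \emph{admissible} if the following three conditions hold:
\begin{enumerate}
\item The schemes $C_1$ and $C_2$ are smooth over $R$.
\item The scheme $Z$ is finite over $R$, and disjoint from the branch locus.
\item The double covering $S'\ra S$ admits a section over $Z$.
\end{enumerate}
\end{definition}

We do not demand that $Z$ is \'etale over $R$, or even reduced. The curves $D_i$ may also have singular fibers.

\begin{theorem}
\label{resolution}
Suppose the pair is admissible. Then there is an algebraic space $X$ and a proper morphism $X\ra V$ that is an isomorphism over $S\smallsetminus Z$, such that $X$ is smooth and proper over $R$, with geometrically connected fibers of dimension three. The preimage of $Z$ has codimension at least two in $X$.
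\end{theorem}

\proof
According to Lemma \ref{product} and condition (1), the scheme $V$ is smooth over $R$ outside the preimage of $Z$.

Let $Z'\subset S'$ be the image of a section as in (3), and $Z''$ be its conjugate. The covering is \'etale over $Z$ by (2), so the preimage of $Z$ is the disjoint union of $Z'$ and $Z''$. Let $U\subset S'$ be the open set obtained by removing $Z''$ and the preimage of the branch locus. Then $U\ra S$ is \'etale, and its image is the complement of the branch locus.

Over $U$ the algebra $\shB$ splits, and we regard $u$ and $\bu$ as the two coordinates of an element in $\O_U\times\O_U$. The base-change $V_U$ is then given by
$$
u\bu=g_1g_2w^2.
$$
Let $W\ra V_U$ be the blowing-up with center $u=g_1=0$. Its ideal is the unit ideal where $u\neq0$, is generated by $g_1$ where $\bu\neq0$, and is generated by $u/w$ where $g_2w\neq0$. So the blowing-up is an isomorphism outside the locus $u=\bu=g_1=g_2=0$. After trivializing the invertible sheaves locally on $U$, we can cover $W$ by four charts:
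\begin{equation}
\label{charts}
\begin{array}{lllll}
\toprule
 & \text{locus} & \text{coordinates over } U & \text{equation} & u/w\\
\midrule
W_1 & w\neq0 & v=u/(g_1w),\ \ \bu/w & v\cdot\bu/w=g_2 & g_1v\\
W_2 & w\neq0 & v'=g_1w/u,\ \ u/w & v'\cdot u/w=g_1 & g_1/v'\\
W_3 & \bu\neq0 & e=w/\bu & \text{none} & g_1g_2e\\
W_4 & u\neq0 & e'=w/u & \text{none} & 1/e'\\
\bottomrule
\end{array}
\end{equation}
The last column expresses the rational function $u/w$, for later use. The two hypersurfaces are indeed the charts of the blowing-up, because $g_1$ is a non-zero divisor on the first, and $u/w$ is a non-zero divisor on the second.

Now observe that $W_1$ is isomorphic to the open set $w\neq0$ in $C_2\times_SU$, and $W_2$ to the corresponding open set in $C_1\times_SU$. The charts $W_3$ and $W_4$ are affine lines over $U$. Hence $W$ is smooth over $R$, of relative dimension three. The geometric fibers of $W\ra U$ over $Z'$ are chains of three projective lines, and the other fibers are conics.

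It remains to descend. The two morphisms $U\ra S$ and $S\smallsetminus Z\ra S$ form an \'etale covering. The fiber product $U\times_SU$ is the disjoint union of the diagonal and an open part of the graph of conjugation. The latter lies over $S\smallsetminus Z$, since we have removed $Z''$. As $W\ra V_U$ is an isomorphism over $S\smallsetminus Z$, the canonical descent datum for $V$ induces a descent datum on the pair formed by $W$ and $V|_{S\smallsetminus Z}$. Such descent data are effective in the category of algebraic spaces (\cite{Stacks}, Tag 0ADV). This yields $X\ra V$ with $X\times_SU=W$.

Properness of $X\ra V$ and smoothness of $X$ over $R$ can be checked on the covering. Since $V$ is projective, $X$ is proper over $R$. The morphism $X\ra S$ is proper and surjective, with geometrically connected fibers of dimension one. This gives the assertion on the fibers over $R$. It also shows that the preimage of $Z$ has dimension at most two, whereas $\dim(X)=4$.
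\qed

\medskip
At an ordinary node this is the classical small resolution of Atiyah \cite{Atiyah}, and the section in (3) decides which of the two small resolutions is taken.

\section{Extending the quaternion algebra}
\label{Extending}

Keep an admissible pair, with the resulting algebraic space $X$. The goal of this section is to extend the class $(\delta,g_2)$ over $X$. For our application a cohomology class is not enough: we need an actual Azumaya algebra of degree two. These algebras correspond to \emph{smooth conic bundles}, that is, \'etale forms of $\PP^1$, both being classified by $\PGL_2$-torsors. A \emph{coordinate} on a smooth conic bundle is a rational function that defines an isomorphism to the relative projective line. We use two standard facts.

First, over a normal noetherian base, an isomorphism between two smooth conic bundles that is given outside a closed set of codimension at least two extends uniquely. Indeed, the space of isomorphisms is a form of $\PGL_2$, and thus affine over the base.

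Second, suppose we have a section $\Gamma$ of a smooth conic bundle over an effective Cartier divisor in the base. \'Etale-locally, choose an equation $e$ for the divisor, and a coordinate $m$ that vanishes on $\Gamma$. The projective line with coordinate $m/e$ does not depend on the choices. Indeed, another coordinate has the form $m'=(a_1m+ea_2)/(a_3m+a_4)$, and then
$$
m'/e=\frac{a_1(m/e)+a_2}{ea_3(m/e)+a_4}
$$
is a transformation with the same determinant. So these projective lines define a new smooth conic bundle, the \emph{elementary transform} along $\Gamma$. It coincides with the old one outside the divisor.

\medskip
Write $X_i\subset X$ for the preimage of $S\smallsetminus D_i$. These are also open subschemes of $V$. Over $X_i$ we have the smooth conic bundle $C_i\times_SX_i$. Recall that the divisor $H\subset V$ defined by $w=0$ is also a closed subscheme of $C_1$. This gives a section $\Gamma$ of $C_1\times_SX_1$ over $H\cap X_1$. Let
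$$
P_1\ra X_1
$$
be the elementary transform along $\Gamma$, and put $P_2=C_2\times_SX_2$.

\begin{theorem}
\label{azumaya}
There is a smooth conic bundle $P\ra X$ whose restriction to $X_i$ is isomorphic to $P_i$, for $i=1,2$. In particular, there is an Azumaya algebra $\shA$ of degree two on $X$ whose class at the generic point is $(\delta,g_2)$.
\end{theorem}

\proof
We write $(u:w)$ for the coordinates on $V$, and $(u_i:w_i)$ for those on $C_i$. We proceed in three steps.

\medskip
\textbf{Step 1.} On $(X_1\cap X_2)\smallsetminus H$, the tautological element $r=u/w$ satisfies $N(r)=g_1g_2$, and $r\equiv\xi_1\xi_2$ modulo $\diff$. Consider the linear map
$$
(u_1,w_1)\longmapsto(u_2,w_2)=(r\bu_1/g_1,\,w_1).
$$
If $u_1\equiv w_1\xi_1$ modulo $\diff$, then $r\bu_1\equiv w_1N(\xi_1)\xi_2\equiv w_1g_1\xi_2$, and hence $u_2\equiv w_2\xi_2$. So the map respects the sheaves $\shE$. The same formula with the indices interchanged gives its inverse. Moreover,
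$$
g_2w_2^2-N(u_2)=\frac{g_2}{g_1}\bigl(g_1w_1^2-N(u_1)\bigr).
$$
We thus obtain an isomorphism $\psi:P_1\ra P_2$ over $(X_1\cap X_2)\smallsetminus H$.

\medskip
\textbf{Step 2.} We now pass to the charts \eqref{charts}, on which $\shB$ is split. Wherever $g_i$ is invertible, the conic $u_i\bu_i=g_iw_i^2$ has the coordinate $m_i=u_i/w_i=g_iw_i/\bu_i$. In these coordinates, $\psi$ becomes
$$
m_1m_2=u/w.
$$
The divisor $H$ is disjoint from $W_1$ and $W_2$. On $W_3$ it has equation $e=0$, and $\Gamma$ is the point $u_1=w_1=0$, where $m_1$ vanishes. So on the part of $W_3$ over $X_1$, the bundle $P_1$ has the coordinate $m_1/e$. On $W_4$ the divisor has equation $e'=0$, the function $1/m_1$ vanishes on $\Gamma$, and $P_1$ has the coordinate $1/(e'm_1)$. The last column of \eqref{charts} gives the equalities
$$
\begin{array}{llcll}
m_1/g_1=v/m_2 & \text{on } W_1, &\qquad& (u/w)/m_1=m_2 & \text{on } W_2,\\[1ex]
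m_1/(g_1e)=g_2/m_2 & \text{on } W_3, && 1/(e'm_1)=m_2 & \text{on } W_4.
\end{array}
$$
In each of them, the left side is a coordinate for $P_1$ where $g_1\neq0$, and the right side is a coordinate for $P_2$ where $g_2\neq0$. Here we use that $v$ divides $g_2$ on $W_1$, and that $u/w$ divides $g_1$ on $W_2$.

\medskip
\textbf{Step 3.} The charts cover the part of $X$ where $\delta\neq0$. So by the first two steps, $\psi$ is an isomorphism over $X_1\cap X_2$, except possibly at the points of $H$ with $\delta=0$. These form a closed set of codimension at least two, because $H$ is finite and flat over $S$. Hence $\psi$ extends over $X_1\cap X_2$, and gluing yields a smooth conic bundle $P^\circ$ over $X_1\cup X_2$.

By Step 2, on each chart the pullback of $P^\circ$ has a coordinate. It therefore extends to the whole chart, as a constant family of projective lines. The complement of $X_1\cup X_2$ is the preimage of $Z$, which has codimension at least two. So on the fiber products of the charts over $X$, the transition isomorphisms stemming from $P^\circ$ extend uniquely, and still satisfy the cocycle condition. This defines the desired $P\ra X$.
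\qed

\section{An admissible pair from the golden ratio}
\label{Golden ratio}

From now on $K=\QQ(\sqrt5)$ and $R=\ZZ[\varphi]$, where $\varphi=(1+\sqrt5)/2$. The element $\varphi$ is a unit, and
$$
\varphi^2=\varphi+1,\quad \sqrt5=2\varphi-1\quadand \varphi^2+\varphi^{-2}=3.
$$
On $\PP^1_R$, with homogeneous coordinates $s,t$, consider the quadratic forms
$$
\eta=\varphi^2(s^2-\varphi st+t^2),\quad \delta=s^2-4\eta\quadand \delta'=t^2-4\eta.
$$
Note that $\eta$ is symmetric in $s$ and $t$. Let $T\subset\PP^2_R$ be the conic
$$
T:\quad \theta^2-s\theta+\eta=0.
$$
Its half-discriminant is $4\varphi^4-\varphi^6-\varphi^2=\varphi^4$, so \emph{$T$ is smooth over $R$}. The projection $T\ra\PP^1_R$ is a double covering with branch locus $\delta=0$. The binary form $\delta$ has discriminant $-16\varphi^4$ and takes the value $-3$ at $s=t=1$. So it is negative definite at both real places, and $T$ has no real points.

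Let $S\ra\PP^1_R$ be the Hirzebruch surface obtained from the total space of $\O(2)$ by adding a section $\Sigma$ at infinity, and put $S'=S\times_{\PP^1}T$. Write $y$ for the fiber coordinate, which has weight two, and let $\shM$ be the tensor product of $\O_S(\Sigma)$ with the pullback of $\O(2)$. Weighted homogeneous polynomials of degree $2n$ in $s,t,y$ then define sections of $\shM^{\otimes n}$. Set
\begin{equation}
\label{data}
\begin{aligned}
g_1&=y^2+sty+\eta(s^2+t^2-4\eta), &\qquad \xi_1&=y+t\theta,\\
g_2&=(y+\varphi\eta)(y+\varphi\eta+\delta), & \xi_2&=y+\varphi\eta.
\end{aligned}
\end{equation}
We have $g_1=N(\xi_1)+\delta\eta$ and $g_2=N(\xi_2)+\delta(y+\varphi\eta)$, so these are norm data. Both $g_i$ are monic in $y$, hence the curves $D_i$ are disjoint from $\Sigma$. The curve $D_2$ is the union of two sections, and everything hinges on the values of $g_1$ along them:

\begin{lemma}
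\label{identities}
With the linear form $l=s-\sqrt5\,t$, we have
$$
g_1|_{y=-\varphi\eta}=-\eta^2\quadand g_1|_{y=-\varphi\eta-\delta}=t^4+st^2l+\eta l^2.
$$
\end{lemma}

\proof
The first value is $\eta(s^2-\varphi st+t^2)+(\varphi^2-4)\eta^2=(\varphi^{-2}+\varphi^2-4)\eta^2=-\eta^2$. By Taylor expansion, the second is
$$
-\eta^2+\delta(2\varphi\eta-st)+\delta^2=s^4-s^3t+\eta\bigl((\varphi-1)s^2+(5-6\varphi)st+(7-\varphi)t^2\bigr).
$$
Multiplying out, one finds that both this expression and $t^4+st^2l+\eta l^2$ are equal to
$$
(\varphi+1)s^4-(8\varphi+3)s^3t+(14\varphi+13)s^2t^2-(18\varphi+6)st^3+(5\varphi+6)t^4.
$$
This proves the second identity.
\qed

\begin{proposition}
\label{pair is admissible}
The pair of norm data \eqref{data} is admissible.
\end{proposition}

\proof
We start with condition (1). The $C_i$ are smooth over a neighborhood of $\Sigma$, so it suffices to work over $S\smallsetminus\Sigma$. There the forms \eqref{ternary form} are
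\begin{align*}
Q_1&=x_1^2+sx_1x_2+\eta x_2^2+tx_1w+\eta w^2-y\cdot wx_2,\\
Q_2&=x_1^2+sx_1x_2+\eta x_2^2+(y+\varphi\eta)\cdot w(w-x_2).
\end{align*}
In both cases the derivative with respect to $y$ is a product of two linear forms. Thus it is enough to check that the hyperplane sections defined by these linear forms are smooth over $R$, of relative dimension two. For $Q_1$, setting $w=0$ or $x_2=0$ gives the respective equations
$$
x_1^2+sx_1x_2+\eta x_2^2=0\quadand x_1^2+tx_1w+\eta w^2=0.
$$
For $Q_2$, setting $w=0$ or $w=x_2$ gives the first of these. Each of the two equations defines a line bundle over a copy of $T$, where for the second we use the symmetry of $\eta$. Since $T$ is smooth, (1) follows.

Suppose some point of $Z$ satisfies $\delta=0$. Then $g_2=0$ gives $y=-\varphi\eta$ at this point, and $g_1=0$ gives $\eta=0$, by Lemma \ref{identities}. Hence $s^2=\delta+4\eta=0$, and then $\eta=0$ forces $t=0$, contradiction. So $Z$ is disjoint from the branch locus.

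The two sections forming $D_2$ meet only over the branch locus. By Lemma \ref{identities}, the scheme $Z$ is therefore isomorphic to the disjoint union of the closed subschemes
$$
Z_1:\ \eta^2=0\quadand Z_2:\ t^4+st^2l+\eta l^2=0
$$
of $\PP^1_R$. In both equations the coefficient of $s^4$ is a unit, so $Z$ is finite over $R$. This gives (2).

It remains to lift $Z_1$ and $Z_2$ to $T$. Over the subscheme $\eta=0$ we have the section $\theta=0$. It extends to the infinitesimal thickening $Z_1$, because the covering is \'etale there. The form $l$ has no zero on $Z_2$, since $l=0$ would imply $t=0$ and then $s=0$. So $\theta=-t^2/l$ is defined on $Z_2$, and
$$
\theta^2-s\theta+\eta=(t^4+st^2l+\eta l^2)/l^2=0.
$$
This establishes (3).
\qed

\medskip
Let $X$ and $\shA$ be the algebraic space and the Azumaya algebra furnished by Theorems \ref{resolution} and \ref{azumaya}. For a point $x$ with values in a field, we write $\shA(x)$ for the resulting quaternion algebra.

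\begin{theorem}
\label{threefold}
The algebraic space $X$ is smooth and proper over $R=\ZZ[\varphi]$, with geometrically connected fibers of dimension three. Moreover:
\begin{enumerate}
\item There are points $a_0,a_1\in X(K)$ such that $\shA(a_0)$ is split, whereas $\shA(a_1)$ is non-split at both real places.
\item For every finite extension $K\subset F$ and every $x\in X(F)$, the number of real places of $F$ at which $\shA(x)$ is non-split is even.
\end{enumerate}
In particular, $X(K)$ is not dense in $\prod_{v\mid\infty}X(K_v)$.
\end{theorem}

\proof
The first assertion follows from Proposition \ref{pair is admissible} and Theorem \ref{resolution}. For (1) we work over the point $s=t=1$ of $\PP^1_K$, where $\eta=1$ and $\delta=-3$. At its preimage on $\Sigma$ we may trivialize $\shM$ by $y$, and get $g_1=g_2=1$. Let $a_0$ be the point $(u:w)=(1:1)$ on the fiber of $V$. It belongs to $X_2$, so $\shA(a_0)$ has class $(-3,1)=0$.

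At the point $y=-\varphi$ we have $g_1=-1$ and $g_2=0$. Let $a_1$ be the point $(u:w)=(0:1)$ on the fiber of $V$. It belongs to $X_1\smallsetminus H$, where $P$ is the pullback of $C_1$. Thus $\shA(a_1)$ has class $(-3,-1)$, which is non-trivial at both real places.

For (2), let $v$ be a finite place of $F$. By the valuative criterion for proper algebraic spaces (\cite{Stacks}, Tag 0A40), the point $x$ extends over the valuation ring $\O_v\subset F_v$. Since $\Br(\O_v)=0$, the algebra $\shA(x)$ splits over $F_v$. The assertion now follows from Hilbert's Reciprocity Law.

The condition that $\shA$ splits is open and closed on the real points, because it is detected by the signature of the reduced norm. So by (1) and (2), the pair $(a_0,a_1)\in\prod_{v\mid\infty}X(K_v)$ does not belong to the closure of $X(K)$.
\qed

\medskip
We close this section by describing the geometric generic fiber $\bar X=X\otimes_R\bar K$.

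\begin{proposition}
\label{geometry}
The threefold $\bar X$ is unirational. The class of $\shA$ is non-trivial over its function field, so $\bar X$ is not stably rational. Furthermore, $\bar X$ is not a scheme.
\end{proposition}

\proof
In this proof everything is base-changed to $\bar K$. The surface $H\simeq S'$ is ruled over the conic $T$, hence rational. The conic bundle $V\times_SH\ra H$ has a section, so it is rational as well, and it dominates $V$.

The forms $\delta$ and $\delta'$ have simple zeros. They are not proportional, because both are definite while $\delta-\delta'=s^2-t^2$ is indefinite. So none of $\delta,\delta',\delta\delta'$ is a square. The discriminant of $g_1$ with respect to $y$ equals $\delta\delta'$. It follows that $D_1$ is integral, and that $\delta$ is a non-square in the function field of each of the three components of $D_1\cup D_2$.

Consequently $(\delta,g_2)$ is ramified along $D_2$ and unramified along $D_1$, whereas $(\delta,g_1g_2)$ is ramified along $D_1$. By Witt's Theorem, the kernel of $\Br\bar K(S)\ra\Br\bar K(V)$ is generated by the class $(\delta,g_1g_2)$ of the generic conic (\cite{GS}, Section 5.4). Thus $(\delta,g_2)$ does not lie in the kernel. Any smooth projective variety with a birational morphism to $\bar X$ therefore has non-trivial Brauer group, and cannot be stably rational.

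The generic conic has no rational point, so its Picard group is generated by $H$. By the above, the preimage in $V$ of each prime divisor on $S$ is a prime divisor. Since $\bar X\ra V$ is an isomorphism in codimension one, $\Pic(\bar X)$ is generated by $H$ and $\Pic(S)$. All these classes have degree zero on the curves contracted by $\bar X\ra V$. On a smooth proper scheme, however, the complement of an affine open set meeting a given integral curve is a divisor of positive degree on that curve.
\qed

\section{Isotropic planes and the Hasse principle}
\label{Isotropic planes}

Let $F$ be a finite extension of $K=\QQ(\sqrt5)$ with a real place $v_0$. The goal of this final section is to establish:

\begin{theorem}
\label{hasse}
There is a smooth proper algebraic space $Y\ra\Spec(\O_F)$, with geometrically connected fibers of dimension ten and geometrically unirational generic fiber, such that:
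\begin{enumerate}
\item For each place $v$ of $F$, we have $Y(F_v)\neq\varnothing$.
\item For each finite extension $F\subset F'$ of odd degree, we have $Y(F')=\varnothing$.
\end{enumerate}
In particular, the structure morphism has no section.
\end{theorem}

The proof requires a suitable lattice. A quadratic form on a finitely generated projective module is called \emph{unimodular} if its polar form is a perfect pairing.

\begin{lemma}
\label{lattice}
There is a unimodular quadratic $\O_F$-module $L$ of rank four that is hyperbolic at all finite places, negative definite at $v_0$, and positive definite at all other real places.
\end{lemma}

\proof
Let $L_0=\O_F^{\oplus4}$ be endowed with the form of the root system $H_4$, namely
$$
z_1^2+z_2^2+z_3^2+z_4^2-z_1z_2-z_2z_3-\varphi z_3z_4.
$$
The Gram matrix of the polar form has leading principal minors $2$, $3$, $4$ and $8-3\varphi^2=\varphi^{-4}$. So $L_0$ is unimodular, and positive definite at each real place. Over the valuation ring $\O_v$ of a finite place, a unimodular form of rank four is the orthogonal sum of a hyperbolic plane and the norm form of an \'etale quadratic algebra. This holds over the finite residue field, and lifts by Hensel's Lemma. Since our determinant is a square, the quadratic algebra splits. Hence $L_0\otimes\O_v$ is hyperbolic.

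Choose $\lambda\in F^\times$ that is negative at $v_0$ and positive at the other real places, and multiply the form on $L_0\otimes F$ by $\lambda$. At each finite place the new quadratic space is still hyperbolic, so it contains a hyperbolic unimodular $\O_v$-lattice $L_v$. Where $\lambda$ is a unit, we take $L_v=L_0\otimes\O_v$. The $L_v$ are then the completions of an $\O_F$-lattice $L$, which has the desired properties.
\qed

\medskip
For $F=\QQ(\sqrt5)$, one may simply multiply the form on $L_0$ by one of the units $\pm\varphi$.

\medskip
\emph{Proof of Theorem \ref{hasse}.}
We replace $X$ and $\shA$ by their base-changes to $\O_F$. Let $\shA_0\subset\shA$ be the kernel of the reduced trace, endowed with the reduced norm. \'Etale-locally, this is the form $-z_1^2-z_2z_3$. Form the orthogonal sum
$$
\shF=\shA_0\perp(L\otimes\O_X),
$$
which has rank seven. Let $Y\ra X$ be the closed subspace of the Grassmann bundle that parametrizes the subbundles of rank two in $\shF$ on which the quadratic form vanishes identically.

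We first check that $Y\ra X$ is smooth. Let $\Pi\subset\shF(x)$ be such a plane, over a geometric point $x$, and write $\beta$ for the polar form. The radical of $\beta$ is zero, except in characteristic two, where it is a line on which the quadratic form does not vanish. So $\Pi$ meets the radical trivially, and $\shF(x)/\Pi\ra\Pi^\vee$ is surjective. The differential of the three equations defining $Y$ sends $f\in\Hom(\Pi,\shF(x)/\Pi)$ to the quadratic form $z\mapsto\beta(z,f(z))$ on $\Pi$. This map is surjective, because each quadratic form is the restriction of some bilinear form to the diagonal. Thus $Y\ra X$ is smooth and proper, of relative dimension $10-3=7$. Its geometric fibers are flag varieties for $\SO_7$, and in particular non-empty and connected.

Summing up, $Y$ is smooth and proper over $\O_F$, with geometrically connected fibers of dimension ten. Over $\bar F$, an isotropic plane in $L\otimes\bar F$ gives a section of $Y\ra X$. A flag variety with a rational point is rational, so $Y\otimes\bar F$ is birational to $\bar X\times\PP^7$. It is therefore unirational, by Proposition \ref{geometry}.

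Next, let $v$ be a real place and $x\in X(F_v)$. The form on $\shA_0(x)$ has signature $(1,2)$ if $\shA(x)$ is split, and $(3,0)$ otherwise. So the signature of $\shF(x)$ is given by the following table:
$$
\begin{array}{lcc}
\toprule
 & \shA(x)\text{ split} & \shA(x)\text{ non-split}\\
\midrule
v=v_0 & (1,6) & (3,4)\\
v\neq v_0 & (5,2) & (7,0)\\
\bottomrule
\end{array}
$$
A totally isotropic plane exists if and only if both entries of the signature are at least two. \emph{Hence for $v=v_0$ the point $x$ lifts to $Y(F_v)$ if and only if $\shA(x)$ is non-split, and for $v\neq v_0$ it lifts if and only if $\shA(x)$ is split.}

We now verify (1), using the points $a_0,a_1$ from Theorem \ref{threefold}. At $v_0$ the point $a_1$ lifts to $Y$, and at the other real places the point $a_0$ does. If $v$ is finite or complex, the hyperbolic space $L\otimes F_v$ already contains a totally isotropic plane, so every point of $X(F_v)$ lifts.

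It remains to check (2). Seeking a contradiction, suppose there is a point in $Y(F')$, with $[F':F]$ odd, and let $x\in X(F')$ be its image. By the criterion above, the real places of $F'$ at which $\shA(x)$ is non-split are precisely the real places lying over $v_0$. Their number is congruent to $[F':F]$ modulo two, and hence odd. This contradicts Theorem \ref{threefold}\,(2).
\qed

\end{document}
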